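\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\iso}{\cong}
\newcommand{\arr}{\rightarrow}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mfb}{\mathfrak{b}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfh}{\mathfrak{h}}
\newcommand{\mfl}{\mathfrak{l}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfu}{\mathfrak{u}}
\newcommand{\sH}{\mathsf{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
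\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Strong Macdonald theorems for Yangians]{Strong Macdonald theorems for
Yangians and loop spaces of affine flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
    The strong Macdonald theorem for a simple Lie algebra $L$ amounts to a
    calculation of the Hochschild homology of $U(L[z])$. We calculate both the
    Hochschild homology and the Hochschild cohomology of its quantization, the
    Yangian $Y(L)$, in all degrees and all types. The strong Macdonald theorem
    survives quantization unchanged, and consequently an element of $Y(L)$ is
    a sum of commutators if and only if it has trace zero in every
    finite-dimensional module. The Hochschild cohomology, on the other hand,
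    becomes finite-dimensional: it is the cohomology ring of the gauge group
    $\Map(S^2,G)$. We also determine both theories after twisting by a shift
    of the spectral parameter. The main tool is an Eilenberg--Moore theorem
    for a standard parahoric in a twisted loop algebra, which describes its
    homology with coefficients in any smooth module. For the vacuum module at
    level zero the answer is the homology of the based loop space of the
    affine flag variety.
\end{abstract}
\maketitle

\section{Introduction}

Let $L$ be a simple complex Lie algebra with exponents $m_1,\ldots,m_l$, and
let $G$ be the corresponding simply connected group. Hanlon \cite{Ha86} and
Feigin \cite{Fe91} proposed that Macdonald's constant term identity
\cite{Ma82} is the Euler characteristic of a freeness theorem in Lie algebra
cohomology. The theorem was proved by Fishel, Grojnowski, and Teleman
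\cite{FGT08} in the following form:
\begin{equation}\label{E:macdonald}
    \parbox{0.85\textwidth}{
    The restricted cohomology $H^*(L[z]; S^* L[z]^*)$ is freely generated over
    $H^*(L)$ by $l$ classes of cohomological degree $0$ in each $z$-degree $n
    \geq 0$, and $l$ classes of cohomological degree $1$ in each $z$-degree $n
    \geq 1$.}
\end{equation}
Slofstra extended this \emph{strong Macdonald theorem} to standard parahorics
in twisted loop algebras \cite{Sl11}. Frenkel and Teleman quantized the
coefficients, replacing them with the vacuum module at the critical level
\cite{FT06}.

One can instead quantize the current algebra itself. By the PBW theorem,
(\ref{E:macdonald}) is a description of the Hochschild homology of $U(L[z])$,
and this Hopf algebra has a canonical deformation, Drinfeld's Yangian $Y =
Y(L)$ \cite{Dr87}. In this paper we determine the Hochschild homology and
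cohomology of $Y$. On the homology side we show:
\begin{equation}\label{E:homology}
    \parbox{0.85\textwidth}{
    Every class in (\ref{E:macdonald}) survives quantization, so that
    $\gr HH_*(Y) \iso HH_*(U(L[z]))$. In particular, finite-dimensional
    characters separate the elements of $Y/[Y,Y]$.}
\end{equation}
Cohomology is the harder problem, since there is no counterpart of
(\ref{E:macdonald}) to start from. Already $HH^1(U(L[z]))$ is
infinite-dimensional, as it contains all polynomial vector fields on the line.
Quantization removes almost everything, and what remains is topological:
\begin{equation}\label{E:cohomology}
    \parbox{0.85\textwidth}{
    $HH^*(Y)$ is an exterior algebra with generators in degrees $2m_i+1$ and
    $2m_i-1$, for $i = 1,\ldots,l$. In other words, $HH^*(Y) \iso
    H^*(\Map(S^2,G);\C)$.}
\end{equation}
Both answers are sensitive to the spectral parameter. If the bimodule $Y$ is
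twisted by a non-zero shift $z \mapsto z+c$, then the cohomology vanishes and
the homology drops to $H_*(L)$.

To prove (\ref{E:cohomology}) we use the second classical limit of $Y$, the
ring of functions on the big cell of the thick affine Grassmannian
\cite{KWWY14}. This leads to the homology of $L[z]$ with coefficients in the
vacuum module. Unlike the cohomology studied in \cite{FT06}, this homology
comes from a complex which is infinite-dimensional in each $z$-degree, so that
neither Euler characteristics nor finite-dimensional Hodge theory are
available. We solve the problem in the setting of \cite{Sl11}. If $\mfp$ is a
standard parahoric in a twisted loop algebra $\mfg$, and $M$ is any smooth
$\mfg$-module, we show that the homology of $\mfp$ with coefficients in $M$ is
obtained from that of $\mfg$ just as the homology of a fibre is obtained from
that of the total space in the Eilenberg--Moore theorem \cite{EM66}. The base
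of the fibration is the affine flag variety $X$. For the vacuum module the
total space is contractible, and the fibre is the loop space $\Omega X$. When
$X \simeq \Omega G$ is the affine Grassmannian, this accounts for the second
factor of $\Map(S^2,G) = G \times \Omega^2 G$.

The Eilenberg--Moore formula is false for general pairs of Lie algebras. It
holds here because of a factorization property of modules of level zero. For
evaluation modules at distinct points, factorization is due to Teleman
\cite{Te95} \cite{Te98}, whose methods are also the basis for the geometric
part of \cite{FGT08}. We prove the version we need by adapting Demazure's
proof of Bott's theorem \cite{De76}. The new point is that factorization
implies a Hurewicz theorem for the inclusion $\mfp \subset \mfg$ (Proposition
\ref{P:hurewicz}).

Passing to a Poisson limit in order to calculate Hochschild groups is an idea
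of Brylinski \cite{Br88}, and was applied to quantum groups of finite type by
Feng and Tsygan \cite{FeT91}. The proof of (\ref{E:homology}) follows the
strategy of \cite{FT06}, in that we lift the generators of
(\ref{E:macdonald}) one at a time. The Hochschild homology of the Yangian
occurs in Costello's work on four-dimensional gauge theory \cite{Co13}, and
low-degree cohomology is used in the proof of Drinfeld's uniqueness theorem
\cite{GWX25}. We are not aware of an earlier calculation of $HH_*(Y)$ or
$HH^*(Y)$ in all degrees, even for $L = \mathfrak{sl}_2$. We do not treat
quantum loop algebras or shifted Yangians.

\subsection{Organization}
The results are stated in Section \ref{S:overview}. Section
\ref{S:factorization} proves the factorization property, and Section
\ref{S:EM} deduces the Eilenberg--Moore theorem. The Hochschild cohomology of
the Yangian is calculated in Section \ref{S:cohomology}, and the Hochschild
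homology in Section \ref{S:homology}.

\tableofcontents

\section{Cohomology of Yangians and standard parahorics}\label{S:overview}

\subsection{Notation and terminology}

Our notation for loop algebras follows \cite{Sl11}. Let $\sigma$ be a diagram
automorphism of $L$ of order $k$, possibly trivial, and let $\mfg = L[z^{\pm
1}]^{\tilde{\sigma}}$ be the twisted loop algebra. It is generated by Chevalley
$\mathfrak{sl}_2$-triples $\{e_i,h_i,f_i\}$, $i=0,\ldots,l_0$. The $h_i$ span a
Cartan subalgebra $\mfh_0$ of $L^{\sigma}$ and satisfy a relation $\sum a_i h_i
= 0$ with all $a_i > 0$ \cite{Ka90}. We write $\alpha_i \in \mfh_0^*$ for the
weight of $e_i$, and call $\lambda \in \mfh_0^*$ \emph{integral} if
$\lambda(h_i) \in \Z$ for all $i$. The Iwahori subalgebra is $\mfb = \mfh_0
\oplus \mfn$, where $\mfn$ is generated by the $e_i$.

Throughout, $\mfp$ is a \emph{standard parahoric}, meaning a subalgebra with
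$\mfb \subset \mfp \subset L[z]^{\tilde{\sigma}}$. We write $\mfp = \mfg_0
\oplus \mfu$ for its Levi decomposition, $\overline{\mfu}$ for the subalgebra
opposite to $\mfu$, and $X$ for the affine flag variety of type $\mfp$. Let
$\tilde{\mfg} = \mfg \oplus \C K$ be the central extension with cocycle $\Res
(dx,y)$. The cocycle vanishes on $\mfp$, so $\mfp$ is a subalgebra of
$\tilde{\mfg}$. A $\tilde{\mfg}$-module has \emph{level} $\kappa$ if $K$ acts
by the scalar $\kappa$.

\begin{defn}
    A $\mfg$-module is \emph{integrable} if $\mfh_0$ acts semisimply and all
    $e_i$ and $f_i$ act locally nilpotently. A module over $\mfp$ or
    $\tilde{\mfg}$ is \emph{smooth} if it is a union of finite-dimensional
    $\mfp$-submodules, on each of which $\mfu$ acts nilpotently and $\mfh_0$
    acts semisimply with integral weights.
\end{defn}

The exterior powers of $\mfg$ and $\tilde{\mfg}$ are integrable. The
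\emph{vacuum module}
\begin{equation*}
    \V_{\kappa} = U(\tilde{\mfg}) \otimes_{U(\mfp \oplus \C K)} \C_{\kappa}
\end{equation*}
is smooth.

Whenever homology is taken relative to $\mfg_0$, the coefficients are assumed
to be a direct sum of finite-dimensional irreducible $\mfg_0$-modules, and
similarly for $\mfh_0$. Thus $C_*(\mfp,\mfg_0;M) = (\bigwedge^* (\mfp/\mfg_0)
\otimes M)_{\mfg_0}$ is an exact functor of $M$. We abbreviate
\begin{equation*}
    \sH_*(M) = H_*(\mfp,\mfg_0;M).
\end{equation*}
Complexes of coefficients are graded homologically and are always bounded
below. Duals are full duals unless we call them restricted, so
$H^*(\mfp,\mfg_0;M^*) = \sH_*(M)^*$.

\subsection{The two classical limits of the Yangian}\label{SS:yangian}

In all statements about the Yangian, $\sigma$ is trivial, $\mfp = L[z]$, and
$\mfg_0 = L$. Let $\mcU$ be the kernel of $G[[z^{-1}]] \arr G$, and let $\mcO$
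be its graded coordinate ring. A non-zero multiple of the residue pairing makes
$(\mfg,\mfp,\overline{\mfu})$ a graded Manin triple. This identifies $\mfp$
with the cotangent space of $\mcU$ at the identity, and makes $\mcU$ a
Poisson--Lie group.

Let $Y$ be the Yangian of $L$ at $\hbar = 1$, with coproduct $\Delta(h) = \sum
h' \otimes h''$ and antipode $S$. We use the following standard facts.
\begin{enumerate}
    \item[(Y1)] There are a basis $\{x_a\}$ of $L$ and elements $X_{a,r}$, $r
        \geq 0$, of the augmentation ideal whose ordered monomials form a basis
        of $Y$. Assigning degree $r$ to $X_{a,r}$ defines a Hopf algebra
        filtration $F$, and $\gr^F Y \iso U(\mfp)$ as Hopf algebras, with
        $X_{a,r} \mapsto x_a z^r$. In particular $F_0 = U(L)$ \cite{Dr87}
        \cite{Le93}.
    \item[(Y2)] Assigning degree $r+1$ to $X_{a,r}$ defines a second Hopf
        algebra filtration $\Gamma$. The algebra $\gr^{\Gamma} Y$ is
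        commutative, and for a suitable normalization of the pairing it is
        isomorphic to $\mcO$ as a graded Poisson Hopf algebra. The differential
        at the identity of the symbol of $X_{a,r}$ is $x_a z^r$. This is
        Drinfeld--Gavarini duality \cite{Ga02} for the Yangian; see
        \cite[Section 3]{KWWY14}, \cite[Appendix A]{FiT19}, and \cite[Sections
        5 and 6]{We22}.
    \item[(Y3)] There is a derivation $D$ of $Y$ with $D X_{a,r} = r
        X_{a,r-1}$. The \emph{shifts} $\tau_c = \exp(cD)$, $c \in \C$, are Hopf
        algebra automorphisms \cite[Chapter 12]{CP94}.
    \item[(Y4)] For each fundamental weight $\omega_i$ there is a
        finite-dimensional $Y$-module $W_i$ whose restriction to $L$ is the sum
        of $V(\omega_i)$ and irreducibles with smaller highest weights
        \cite[Chapter 12]{CP94}.
\end{enumerate}
Note that $D$ lowers both filtrations by one. We let $Y_c$ denote the bimodule
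$Y$ with the action $a \cdot f \cdot b = a f \tau_c(b)$.

\subsection{Hochschild cohomology}

\begin{thm}\label{T:cohomology}
    The ring $HH^*(Y)$ is the exterior algebra on $2l$ generators, of degrees
    $2m_i+1$ and $2m_i-1$ for $i=1,\ldots,l$. If $c \neq 0$ then $HH^*(Y,Y_c) =
    0$.
\end{thm}

Thus $HH^*(Y)$ has dimension $4^l$. The exponent $1$ occurs exactly once, so
$HH^0$, $HH^1$, and $HH^2$ have dimensions $1$, $1$, and $0$. The first of
these is the familiar fact that $Y$ has trivial centre, and the last shows that
formal deformations of the algebra $Y$ are trivial. We will see in Subsection
\ref{SS:lifting} that $D$ is not inner, so it spans $HH^1(Y)$.

\subsection{Hochschild homology}\label{SS:homology}

There are standard isomorphisms
\begin{equation*}
    HH_*(U(\mfp)) \iso H_*(\mfp;U(\mfp)) \iso H_*(\mfp;S^* \mfp)
\end{equation*}
(see \cite[Section 3.3]{Lo98}). They respect coproducts, because $U(\mfp)$ is
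cocommutative and symmetrization is a map of coalgebras. Let $\mcH_n$ be the
dual of the part of $z$-degree $n$, and let $\mcH = \bigoplus_{n \geq 0}
\mcH_n$.

Choose homogeneous generators $I_1,\ldots,I_l$ of $(S^* L^*)^L$. Regard
$(S^*\mfp)^*$ as the ring of formal functions of $\phi \in \mfp$, and define
$0$- and $1$-cochains of $z$-degree $n$ by
\begin{equation*}
    I_i^{(n)}(\phi) = [z^n]\, I_i(\phi(z)), \qquad
    E_i^{(n)}(x;\phi) = [z^{n-1}]\, (dI_i)_{\phi(z)}(\partial_z x).
\end{equation*}
Theorem B of \cite{FGT08} says that these freely generate the restricted
cohomology relative to $L$. Adjoining the factor $H^*(L)$ and completing in the
symmetric degree, we get
\begin{equation}\label{E:FGT}
    \mcH = H^*(L) \otimes R \otimes \C\bigl[I_i^{(n)} : n \geq 1\bigr] \otimes
        \bigwedge\bigl[E_i^{(n)} : n \geq 1\bigr],
\end{equation}
where $R = \C[[I_1^{(0)},\ldots,I_l^{(0)}]]$.

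\begin{thm}\label{T:homology}
    There is an isomorphism of coalgebras $\gr^F HH_*(Y) \iso HH_*(U(\mfp))$,
    so the graded dual of $\gr^F HH_*(Y)$ is the algebra (\ref{E:FGT}). If $c
    \neq 0$ then $HH_*(Y,Y_c) \iso H_*(L)$.
\end{thm}

\begin{cor}\label{C:density}
    An element of $Y$ is a sum of commutators if and only if its trace
    vanishes on every finite-dimensional $Y$-module. It is enough to use tensor
    products of shifts of the modules $W_i$.
\end{cor}

\subsection{Homology of a parahoric with smooth coefficients}\label{SS:EM}

We return to an arbitrary standard parahoric in a twisted loop algebra. Write
$\Sym V$ for the free super-commutative algebra on a graded vector space $V$.
As recalled in Subsection \ref{SS:trivial}, the cohomology of $A =
C^*(\mfg,\mfg_0)$ is $H^*(X)$, and it lies in $z$-degree zero. Hence there is a
Sullivan minimal model
\begin{equation*}
    \mcM = (\Sym V,d) \arr A
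\end{equation*}
with image in $z$-degree zero, where $V$ lies in degrees $\geq 2$ and is
finite-dimensional in each degree.

Let $\mcE = \mcM \otimes \Sym \overline{V}$ be the acyclic closure of $\mcM$,
that is, the model of the path fibration \cite[Section 16]{FHT01}. Here
$\overline{V}{}^j = V^{j+1}$, $H^*(\mcE) = \C$, and the induced differential on
$\C \otimes_{\mcM} \mcE = \Sym \overline{V}$ is zero. Since $H^*(\mfp,\mfg_0) =
\C$, the restriction $\mcM \arr C^*(\mfp,\mfg_0)$ extends, one generator at a
time, to a map of differential algebras $\mcE \arr C^*(\mfp,\mfg_0)$ with image
in $z$-degree zero. For any complex $M$ of $\mfg$-modules, restriction and
multiplication now give a natural chain map
\begin{equation}\label{E:EM}
    \theta_M : C^*(\mfg,\mfg_0;M^*) \otimes_{\mcM} \mcE \arr
        C^*(\mfp,\mfg_0;M^*).
\end{equation}

\begin{thm}\label{T:EM}
    Let $M$ be a smooth $\tilde{\mfg}$-module of level $\kappa$.
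    \begin{enumerate}
        \item[(a)] If $\kappa \neq 0$ then $H_*(\mfp,\mfg_0;M) = 0$.
        \item[(b)] If $\kappa = 0$ then $\theta_M$ is a quasi-isomorphism, so
            \begin{equation*}
                H^*(\mfp,\mfg_0;M^*) \iso
                    \Tor^{\mcM}\bigl(C^*(\mfg,\mfg_0;M^*),\C\bigr).
            \end{equation*}
        \item[(c)] The algebra $H^*(\mfp,\mfg_0;\V_0^*)$ is isomorphic to the
            free algebra $\Sym \overline{V}$, and lies in $z$-degree zero.
    \end{enumerate}
\end{thm}

Kumar showed that both $A$ and $X$ are formal \cite{Ku85}. Hence $\mcM$ is also
the minimal model of $X$, and the algebra in part (c) is $H^*(\Omega X)$. We
need only the following case.

\begin{cor}\label{C:vacuum}
    Let $\mfp = L[z]$. Then $H^*(\mfp;\V_0^*)$ is an exterior algebra with
    generators of $z$-degree zero and cohomological degrees $2m_i+1$ and
    $2m_i-1$, $i=1,\ldots,l$. If $\kappa \neq 0$ then $H^*(\mfp;\V_{\kappa}^*)
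    = 0$.
\end{cor}
\begin{proof}
    Here $X \simeq \Omega G$, and $H^*(X)$ is a polynomial ring with generators
    in degrees $2m_i$. Therefore $\mcM$ is this polynomial ring with zero
    differential, and $\overline{V}$ has a basis in degrees $2m_i-1$. Since
    $\mfp = L \ltimes \mfu$, the Hochschild--Serre theorem \cite{HS53}, applied
    in homology and dualized, gives a ring isomorphism
    \begin{equation*}
        H^*(\mfp;\V_{0}^*) \iso H^*(L) \otimes H^*(\mfp,L;\V_{0}^*),
    \end{equation*}
    and a similar isomorphism of vector spaces for $\V_{\kappa}$.
\end{proof}

\section{Factorization at level zero}\label{S:factorization}

\subsection{Homology with trivial coefficients}\label{SS:trivial}

The Garland--Lepowsky theorem \cite{GL76} states that each $H_j(\mfu)$ is
finite-dimensional, and that the weights of $H_j(\mfn)$ are the $\rho - w\rho$,
for $w$ of length $j$ in the affine Weyl group. If $\rho - w \rho$ vanishes on
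$\mfh_0$ then $w\rho$ is dominant, so $w = 1$. Thus $H_*(\mfb,\mfh_0) = \C$. We
record three known consequences.

\begin{lemma}\label{L:iwahori}
    For any $\mfp$-module $M$ as above, the map $H_*(\mfb,\mfh_0;M) \arr
    \sH_*(M)$ is an isomorphism. In particular $\sH_*(\C) = \C$.
\end{lemma}
\begin{proof}
    Let $\mfb_0 = \mfb \cap \mfg_0$. If $E$ is a finite-dimensional irreducible
    $\mfg_0$-module, then Kostant's theorem shows that $H_*(\mfb_0,\mfh_0;E)$
    is $E_{\mfg_0}$, placed in degree zero. Apply this to the summands of
    $H_*(\mfu;M)$ in the Hochschild--Serre spectral sequence for the ideal
    $\mfu$ of $\mfb$. The result is $H_*(\mfu;M)_{\mfg_0} = \sH_*(M)$.
\end{proof}

\begin{lemma}\label{L:finite}
    The trivial module has a resolution by finitely generated free $z$-graded
    $U(\mfp)$-modules.
\end{lemma}
\begin{proof}
    The minimal free resolution over $U(\mfu)$ can be chosen
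    $\mfg_0$-equivariantly, and then its terms are $U(\mfp) \otimes_{U(\mfg_0)}
    H_j(\mfu)$. Inducing the Koszul resolution from $\mfg_0$ resolves each term
    by finitely generated free $U(\mfp)$-modules. Hence $\C$ also has such a
    resolution. By Schanuel's lemma, a graded resolution can now be built step
    by step with finitely generated kernels.
\end{proof}

\begin{lemma}\label{L:kumar}
    The homology $H_*(\mfg,\mfg_0)$ lies in $z$-degree zero, and
    $H^*(\mfg,\mfg_0) \iso H^*(X)$ as rings. In particular each
    $H_j(\mfg,\mfg_0)$ is finite-dimensional, and $H_1(\mfg,\mfg_0) = 0$.
\end{lemma}
\begin{proof}
    In $z$-degree zero the complex is that of the Kac--Moody algebra relative
    to its Levi subalgebra, and the isomorphism with $H^*(X)$ is Kumar's
    theorem \cite{Ku85}. It remains to exclude the other degrees.

    There is a spectral sequence converging to $H_*(\mfg)$ with $E^1_{p,q} =
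    H_q(\mfp;\bigwedge^p(\mfg/\mfp))$. Together with Lemma \ref{L:finite}, it
    shows that the $z$-degrees in $H_j(\mfg)$ are bounded above. They are
    bounded below as well, by the Chevalley involution. Hence the vector field
    $z^{kn+1}\partial_z$ acts by zero on $H_j(\mfg)$ for large $n$. These
    vector fields, for $n \in \Z$, span a simple Lie algebra, so $z\partial_z$
    also acts by zero. Finally, consider the spectral sequence
    \begin{equation}\label{E:reductive}
        E^2_{p,q} = H_p(\mfg,\mfg_0;M) \otimes H_q(\mfg_0) \Rightarrow
            H_{p+q}(\mfg;M)
    \end{equation}
    with $M = \C$. In each $z$-degree the lowest non-zero relative homology
    group survives, so there is none outside of $z$-degree zero.
\end{proof}

\subsection{The K\"unneth map}

For complexes $M$ and $N$ of $\mfp$-modules, the diagonal $\mfp \arr \mfp
\oplus \mfp$ induces a natural map
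\begin{equation}\label{E:kunneth}
    \sH_*(M \otimes N) \arr \sH_*(M) \otimes \sH_*(N).
\end{equation}

\begin{defn}
    A complex $M$ of $\mfp$-modules \emph{factorizes} if (\ref{E:kunneth}) is
    an isomorphism for every integrable $\mfg$-module $N$.
\end{defn}

This property is preserved by quasi-isomorphisms, degree shifts, and directed
unions. If two terms of a short exact sequence factorize, then so does the
third, by the five lemma.

\begin{prop}\label{P:factor}
    Every smooth $\mfp$-module factorizes.
\end{prop}
\begin{proof}
    By Lemma \ref{L:iwahori} we can assume that $\mfp = \mfb$. Using the
    closure properties above, it is enough to treat the one-dimensional modules
    $\C_{\lambda}$ with $\lambda$ integral. The trivial module factorizes
    because $\sH_*(\C) = \C$.

    Fix $i$, and let $\mfb \oplus \C f_i = \mfl_i \oplus \mfu_i$ be the Levi
    decomposition of the $i$th minimal parahoric. Let $N'$ be a module for this
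    parahoric which is a sum of finite-dimensional irreducible
    $\mfl_i$-modules. We claim that
    \begin{equation}\label{E:wall}
        \sH_*(\C_{-\alpha_i/2} \otimes N') = 0.
    \end{equation}
    Indeed $\mfn = \C e_i \ltimes \mfu_i$, so the chain complex in question is
    the cone of the map of weight spaces
    \begin{equation*}
        e_i : C_*(\mfu_i;N')_{-\alpha_i/2} \arr C_*(\mfu_i;N')_{\alpha_i/2}.
    \end{equation*}
    Since $C_*(\mfu_i;N')$ is a sum of finite-dimensional $\mfl_i$-modules, and
    the two weights take the values $-1$ and $1$ on $h_i$, this map is
    bijective.

    Now suppose that $\lambda(h_i) = -1-n$ with $n \geq 0$. Let $E$ be the
    irreducible $\mfl_i$-module of lowest weight $\lambda + \alpha_i/2$, with
    $\mfu_i$ acting by zero, and put $T(\lambda) = \C_{-\alpha_i/2} \otimes E$.
    The weights of $T(\lambda)$ are
    \begin{equation*}
        \lambda,\ \lambda+\alpha_i,\ \ldots,\ \lambda + n\alpha_i
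            = s_i \cdot \lambda,
    \end{equation*}
    where $s_i \cdot \lambda = \lambda - (\lambda(h_i)+1)\alpha_i$ is the dot
    action. Applying (\ref{E:wall}) to $E \otimes N$ and to $E$, we see that
    both sides of (\ref{E:kunneth}) vanish for $M = T(\lambda)$. So
    $T(\lambda)$ factorizes. For $n=0$ this says that $\C_{\lambda}$ factorizes
    whenever $\lambda(h_i) = -1$. For $n \geq 1$, the module $T(\lambda)$ has a
    filtration with quotients $\C_{s_i \cdot \lambda}$, $T(\lambda+\alpha_i)$,
    and $\C_{\lambda}$, the middle one being absent when $n=1$. Therefore
    $\C_{\lambda}$ factorizes if and only if $\C_{s_i \cdot \lambda}$ does.

    Thus the property depends only on the dot orbit of $\lambda$ under the
    affine Weyl group. Since $\lambda + \rho$ has positive level, the orbit
    contains a weight $\mu$ with $\mu(h_i) \geq -1$ for all $i$ \cite[Chapter
    6]{Ka90}. If $\mu(h_i) = -1$ for some $i$ we are done. Otherwise the
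    relation $\sum a_i \mu(h_i) = 0$ forces $\mu = 0$, and we are done again.
\end{proof}

\section{The Eilenberg--Moore theorem}\label{S:EM}

\subsection{A Hurewicz theorem}

\begin{prop}\label{P:hurewicz}
    Let $M$ be a complex of $\tilde{\mfg}$-modules of level $\kappa$ which
    factorizes.
    \begin{enumerate}
        \item[(a)] If $\kappa \neq 0$ then $\sH_*(M) = 0$.
        \item[(b)] If $\kappa = 0$ and $H_j(\mfg,\mfg_0;M) = 0$ for $j < n$,
            then $\sH_j(M) = 0$ for $j < n$.
    \end{enumerate}
\end{prop}
\begin{proof}
    Let $\mathfrak{a}$ be $\tilde{\mfg}$ in case (a), and $\mfg$ in case (b).
    In an integrable module $N$ we have $f_i N \subset e_i N + h_i N$, so the
    $\mfp$-coinvariants of $N$ are the same as the $\mfg$-coinvariants. Since
    $\mathfrak{a}$ is integrable and perfect, this gives
    \begin{equation}\label{E:perfect}
        \sH_0(\mathfrak{a}) = 0.
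    \end{equation}

    Consider the absolute Koszul complex $B = \bigwedge^* \mathfrak{a} \otimes
    M$. Its differential commutes with the diagonal action of $\mathfrak{a}$,
    so $B$ is itself a complex of $\mfp$-modules. Filter $B$ by exterior
    degree. The bottom step is the subcomplex $M$, and the $p$th quotient is
    $\bigwedge^p \mathfrak{a} \otimes M$, with degrees raised by $p$.

    Suppose that $\sH_*(M) \neq 0$, and let $m$ be the least degree with
    $\sH_m(M) \neq 0$. Since $M$ factorizes, the homology $\sH_j$ of the $p$th
    quotient is
    \begin{equation*}
        \bigoplus_{r+s+p = j} \sH_r(M) \otimes
            \sH_s\bigl(\textstyle\bigwedge^p \mathfrak{a}\bigr).
    \end{equation*}
    This vanishes when $j \leq m+1$ and $p \geq 1$: for $p \geq 2$ by the
    choice of $m$, and for $p=1$ by (\ref{E:perfect}) as well. Taking the union
    over $p$, we get $\sH_j(B/M) = 0$ for $j \leq m+1$. Therefore
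    \begin{equation}\label{E:survives}
        \sH_m(B) \iso \sH_m(M) \neq 0.
    \end{equation}

    In case (a), the central element $K$ acts on $B$ by a non-zero scalar, and
    this action is null-homotopic by Cartan's formula. So $B$ is acyclic, which
    contradicts (\ref{E:survives}). In case (b), the spectral sequence
    (\ref{E:reductive}) shows that $B$ has no homology in degrees below $n$.
    Hence $\sH_j(B) = 0$ for $j<n$, and (\ref{E:survives}) gives $m \geq n$.
\end{proof}

\subsection{Proof of Theorem \ref{T:EM}}

Part (a) follows from Propositions \ref{P:factor} and \ref{P:hurewicz}.

For part (b), we prove more generally that $\theta_M$ is a quasi-isomorphism
whenever $M$ is a complex of $\mfg$-modules which factorizes. Let $Z(M)$ be the
cone of $\theta_M$. The $\mcM$-module $\mcE$ is the union of the subcomplexes
$\mcM \otimes (\Sym \overline{V})^{\leq j}$, and the successive quotients are
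sums of copies of $\mcM$ with degrees raised by $j \geq 0$. Consequently the
functor $- \otimes_{\mcM} \mcE$ is exact, preserves quasi-isomorphisms, and
preserves the vanishing of cohomology below a given degree. In particular $Z$
is exact and preserves quasi-isomorphisms. We make three observations.

First, $Z(W)$ is acyclic for every trivial module $W$. Indeed, $A \otimes W^*
\arr C^*(\mfg,\mfg_0;W^*)$ is a quasi-isomorphism because the groups
$H_j(\mfg,\mfg_0)$ are finite-dimensional. So the source of $\theta_W$ is
quasi-isomorphic to $W^* \otimes \mcE$. Both the source and the target
therefore have cohomology $W^*$ in degree zero, and $\theta_W$ induces the
identity.

Second, if $M$ factorizes and $H_j(\mfg,\mfg_0;M) = 0$ for $j<n$, then $Z(M)$
has no cohomology in degrees below $n-1$. This is because neither side of
(\ref{E:EM}) has cohomology in degrees below $n$. For the source this was
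noted above, and for the target it is Proposition \ref{P:hurewicz}.

Third, for such an $M$ there is a complex $M''$ which factorizes, has
$H_j(\mfg,\mfg_0;M'') = 0$ for $j < n+1$, and satisfies $H^*(Z(M'')) \iso
H^*(Z(M))$. To construct it, take the standard projective resolution
\begin{equation*}
    M' = U(\mfg) \otimes_{U(\mfg_0)}
        \bigl(\textstyle\bigwedge^*(\mfg/\mfg_0) \otimes M\bigr) \arr M,
\end{equation*}
whose complex of $\mfg$-coinvariants is $C_*(\mfg,\mfg_0;M)$. Let $W =
H_n(\mfg,\mfg_0;M)$, and let $W[n]$ be this trivial module placed in degree
$n$. Choose a chain map from the coinvariants to $W[n]$ which induces the
identity on $H_n$. It gives a surjection $M' \arr W[n]$, and we let $M''$ be
the kernel. Both $M'$ and $W[n]$ factorize, so $M''$ does too. The map
\begin{equation*}
    H_j(\mfg,\mfg_0;M') \arr H_j(\mfg,\mfg_0;W[n])
        = H_{j-n}(\mfg,\mfg_0) \otimes W
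\end{equation*}
is an isomorphism for $j \leq n$, and its target vanishes for $j = n+1$ by
Lemma \ref{L:kumar}. Hence $H_j(\mfg,\mfg_0;M'') = 0$ for $j \leq n$. The first
observation shows that $Z(M')$ and $Z(M'')$ have the same cohomology.

Since $M$ is bounded below, the hypothesis of the second observation holds for
some $n$. By the third we can make $n$ arbitrarily large without changing
$H^*(Z(M))$. Thus $Z(M)$ is acyclic.

For part (c), note that $\V_0 = U(\mfg)/U(\mfg)\mfp$ is a cocommutative
coalgebra on which $\mfg$ acts by coderivations. So $A' =
C^*(\mfg,\mfg_0;\V_0^*)$ is a super-commutative differential algebra, and
$\theta_{\V_0}$ is an algebra map. By Shapiro's lemma $H^*(A') =
H^*(\mfp,\mfg_0) = \C$. Hence the augmentation $A' \arr \C$ given by evaluation
on the vacuum vector is a quasi-isomorphism. We obtain quasi-isomorphisms of
algebras
\begin{equation*}
    \Sym \overline{V} = \C \otimes_{\mcM} \mcE \longleftarrow
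        A' \otimes_{\mcM} \mcE \longrightarrow C^*(\mfp,\mfg_0;\V_0^*).
\end{equation*}
The maps from $\mcM$ and $\mcE$ were chosen with image in $z$-degree zero. So
both arrows commute with loop rotation, acting trivially on $\mcE$, and the
cohomology lies in $z$-degree zero. \qed

\section{Calculation of Hochschild cohomology}\label{S:cohomology}

From now on $\mfg = L[z^{\pm 1}]$ and $\mfp = L[z]$.

\subsection{Dual vacuum modules and the dressing action}

Let $\mcO_{\kappa}$ be the restricted dual of $\V_{\kappa}$. If cohomology is
computed with the resolution of Lemma \ref{L:finite}, then
$H^j(\mfp;\mcO_{\kappa})$ and $H^j(\mfp;\V_{\kappa}^*)$ are the sum and the
product of the same homogeneous pieces. Corollary \ref{C:vacuum} therefore
holds with $\mcO_{\kappa}$ in place of $\V_{\kappa}^*$.

As a $\overline{\mfu}$-module $\V_{\kappa}$ is $U(\overline{\mfu})$, so each
$\mcO_{\kappa}$ is identified with $\mcO$ as a vector space. Let $\pi$ be the
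Poisson bivector of $\mcU$. For $x \in \mfp$ let $x^R$ be the right-invariant
$1$-form equal to $x$ at the identity, and let $\varrho(x) = \pi(x^R,\cdot)$ be
the dressing vector field \cite{LW90}.

\begin{lemma}\label{L:dressing}
    The algebra $\mcO$ with the action $\varrho$ is isomorphic to $\mcO_0$. If
    $\gamma : \mfp \arr \mcO$ is a non-zero $1$-cocycle of $z$-degree zero,
    then $\mcO$ with the action $x \cdot f = \varrho(x) f + \gamma(x) f$ is
    isomorphic to $\mcO_{\kappa}$ for some $\kappa \neq 0$.
\end{lemma}
\begin{proof}
    For $\xi \in \overline{\mfu}$ let $\xi^R$ be the right-invariant vector
    field, and set $\varrho(\xi) = -\xi^R$. Since $\pi$ is multiplicative, its
    Lie derivative along $\xi^R$ is the right-invariant bivector $x \wedge y
    \mapsto \xi([x,y])$. The Leibniz rule gives
    \begin{equation*}
        [\varrho(\xi),\varrho(x)] = \varrho(\ad^*_{\xi} x - \ad^*_x \xi),
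    \end{equation*}
    which is the mixed bracket of the double $\mfg = \overline{\mfu} \oplus
    \mfp$. So $\mfg$ acts on $\mcO$ by derivations. Evaluation at the identity
    is $\mfp$-invariant because $\pi$ vanishes there, and hence induces a
    $\mfg$-equivariant algebra map $\mcO \arr \mcO_0$. This map is bijective,
    since $\mcO$ and $U(\overline{\mfu})$ are perfectly paired in each degree.

    The coproduct of $U(\overline{\mfu})$ is a $\tilde{\mfg}$-equivariant map
    $\V_{\kappa+\kappa'} \arr \V_{\kappa} \otimes \V_{\kappa'}$, so
    multiplication $\mcO_{\kappa} \otimes \mcO_{\kappa'} \arr
    \mcO_{\kappa+\kappa'}$ is equivariant. It follows that $x \in \mfp$ acts on
    $\mcO_{\kappa}$ by $\varrho(x) + \gamma_{\kappa}(x)$, where
    $\gamma_{\kappa}(x) = x \cdot 1$ is a cocycle of $z$-degree zero. This
    cocycle is additive and polynomial in $\kappa$, so $\gamma_{\kappa} =
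    \kappa \gamma_1$. Also $\gamma_1 \neq 0$, since $(xz)(yz^{-1})$ acts on the
    vacuum vector of $\V_1$ by $(x,y)$ for $x,y \in L$.

    The only $0$-cochains of $z$-degree zero are the constants, so there are no
    non-zero $1$-coboundaries of $z$-degree zero. By Corollary \ref{C:vacuum},
    $H^1(\mfp;\mcO_0)$ is one-dimensional. Thus $\gamma = \kappa \gamma_1$ for
    some $\kappa \neq 0$.
\end{proof}

Right-invariant forms trivialize the cotangent bundle of $\mcU$, and identify
its Poisson complex with $C^*(\mfp;\mcO)$. So Corollary \ref{C:vacuum} also
says that the Poisson cohomology of $\mcU$ is $H^*(\Map(S^2,G))$.

\subsection{The adjoint action}

Let $Y_c^{\ad}$ be the space $Y$ with the left action
\begin{equation*}
    h \triangleright f = \sum h' f\, \tau_c(S h'').
\end{equation*}
Since $Y$ is a Hopf algebra with bijective antipode,
\begin{equation}\label{E:GK}
    HH^*(Y,Y_c) \iso \Ext_Y^*(\C,Y_c^{\ad}).
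\end{equation}
For $c=0$ this is a ring isomorphism, where the cup product on the right comes
from the multiplication of $Y_0^{\ad}$ \cite{GK93} \cite[Section 9.4]{Wi19}.
The next lemma lets us take one classical limit in the algebra and the other in
the module.

\begin{lemma}\label{L:adjoint}
    We have $F_r \triangleright \Gamma_s \subset \Gamma_{r+s}$. The resulting
    $\mfp$-module $\gr^{\Gamma} Y_c^{\ad}$ is isomorphic to $\mcO_0$ if $c=0$,
    compatibly with multiplication, and to some $\mcO_{\kappa}$ with $\kappa
    \neq 0$ if $c \neq 0$.
\end{lemma}
\begin{proof}
    Let $h = X_{a,r}$, so that $h \in \Gamma_{r+1}$, and let $f \in \Gamma_s$.
    Since $\sum h' S h'' = 0$,
    \begin{equation}\label{E:adjoint}
        h \triangleright f = \sum [h',f]\, \tau_c(S h'')
            + f \sum h' (\tau_c-1)(S h'').
    \end{equation}
    The coproduct and antipode preserve $\Gamma$, while commutators and
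    $\tau_c-1$ lower it by one. So both terms lie in $\Gamma_{r+s}$. The first
    statement follows by taking products of generators.

    Let $\varphi \in \mcO$ be the symbol of $h$, and let $x = x_a z^r$. The
    symbol of the first term of (\ref{E:adjoint}) is $\sum \{\varphi',f\}\,
    S\varphi''$, where we also write $f$ for its symbol. The $1$-form $\sum
    S\varphi''\, d\varphi'$ sends the tangent vector of a curve $g_t$ to the
    derivative of $\varphi(g_t g_0^{-1})$ at $t=0$, so by (Y2) it is $x^R$.
    Hence $x$ acts on $\gr^{\Gamma} Y$ by $\varrho(x) + \gamma(x)$, where
    $\gamma(x)$ is the class of $\sum h'(\tau_c-1)(Sh'')$ in
    $\Gamma_r/\Gamma_{r-1}$. Because this is an action, $\gamma$ is a cocycle
    of $z$-degree zero, and it vanishes if $c=0$.

    For $r = 1$, (Y1) gives $\Delta h \in h \otimes 1 + 1 \otimes h + F_0
    \otimes F_0$ and $Sh \in -h + F_0$. Since $\tau_c$ fixes $F_0$, we find
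    that $\gamma(x_a z)$ is the symbol of $-cX_{a,0}$. So $\gamma \neq 0$ if $c
    \neq 0$, and Lemma \ref{L:dressing} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T:cohomology}}

The resolution of Lemma \ref{L:finite} lifts to a resolution $P_* \arr \C$ by
finitely generated filtered free modules over $(Y,F)$, such that $\gr P_*$ is
the original resolution \cite[Section 7.6]{MR01}. By Lemma \ref{L:adjoint},
$(Y_c^{\ad},\Gamma)$ is a filtered module over $(Y,F)$. Hence
$\Hom_Y(P_*,Y_c^{\ad})$ is a filtered complex. Each of its terms is a finite
sum of copies of $(Y,\Gamma)$ with shifted filtration. So the filtration is
exhaustive and bounded below in each cohomological degree, and by (\ref{E:GK})
there is a convergent spectral sequence
\begin{equation*}
    E_1 = H^*(\mfp;\gr^{\Gamma} Y_c^{\ad}) \Rightarrow HH^*(Y,Y_c),
\end{equation*}
in which $d_r$ lowers $z$-degree by $r$.

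If $c \neq 0$, then $E_1 = 0$ by Lemma \ref{L:adjoint} and Corollary
\ref{C:vacuum}. If $c = 0$, then $E_1$ is the exterior algebra of Corollary
\ref{C:vacuum}, which lies entirely in $z$-degree zero. All differentials
therefore vanish, and the filtration on $HH^*(Y)$ has a single jump, at zero.

It remains to compare products. The complex $P_* \otimes P_*$ is a filtered
resolution of $\C$ whose associated graded complex is also a resolution. Hence
a diagonal $P_* \arr P_* \otimes P_*$ can be chosen to preserve filtrations,
and it induces a diagonal for $\gr P_*$. The spectral sequence is then
multiplicative, so $HH^*(Y) = \gr HH^*(Y) \iso E_1$ as rings. \qed

\section{Spectral sequence argument for Hochschild homology}\label{S:homology}

\subsection{Lifting the generators}\label{SS:lifting}

The filtration $F$ on the Hochschild complex $(C_*(Y),b)$ is non-negative and
exhaustive. It gives a convergent spectral sequence of coalgebras
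\begin{equation}\label{E:spectral}
    E^1 = HH_*(U(\mfp)) \Rightarrow HH_*(Y),
\end{equation}
where the coproduct is induced by $\Delta$ and the Alexander--Whitney map. A
cocycle in $C_*(Y)^*$ which vanishes on $F_{n-1}$ has a \emph{leading term} in
$\mcH_n$. Let $\mcL_n$ be the closure of the space of leading terms, in the
topology of pointwise convergence on $\mcH_n$. Then $\mcL = \bigoplus \mcL_n$
is a subalgebra of $\mcH$.

\begin{lemma}\label{L:traces}
    Let $\chi_i$ be the character of $W_i$, and let $\chi_i^{(n)} = \chi_i
    \circ D^n/n!$. The leading terms of the traces $\chi_i^{(n)}$ generate a
    subalgebra of $R[I_i^{(n)} : n \geq 1]$ which is dense in each $z$-degree.
\end{lemma}
\begin{proof}
    The functional $\chi_i^{(n)}$ is a trace because $D$ is a derivation, and
    it vanishes on $F_{n-1}$ because $D$ lowers $F$. On $U(\mfp)$ the
    derivation $D$ induces $\partial_z$, and on elements of $z$-degree $n$ the
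    operator $\partial_z^n/n!$ is evaluation at $z=1$. So the leading term of
    $\chi_i^{(n)}$ is the formal function
    \begin{equation*}
        \phi \mapsto [z^n]\, \psi_i(\phi(z)), \qquad \text{where }
            \psi_i(y) = \operatorname{tr}_{W_i}(\exp y) \text{ for } y \in L.
    \end{equation*}
    By (Y4), the $G$-characters of the $W_i$ freely generate $\C[G]^G$. The
    exponential map identifies the completion of this ring at the identity with
    $\C[[I_1,\ldots,I_l]]$. Hence the $\psi_i - \psi_i(0)$ are formal
    coordinates, and the leading terms with $n = 0$ generate a dense subalgebra
    of $R$. For $n \geq 1$ the leading term of $\chi_i^{(n)}$ is
    \begin{equation*}
        \sum_j \frac{\partial \psi_i}{\partial I_j}\bigl(I^{(0)}\bigr)\,
            I_j^{(n)}
    \end{equation*}
    plus a polynomial over $R$ in the $I_j^{(r)}$ with $0<r<n$. The Jacobian
    matrix is invertible over $R$, so the lemma follows by induction on $n$.
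\end{proof}

In particular $\chi_i \circ D \neq 0$, so $D$ is not inner.

To reach cohomological degree one we use the cap product with $D$,
\begin{equation*}
    \iota(a_0 \otimes a_1 \otimes \cdots \otimes a_q)
        = a_0 D(a_1) \otimes a_2 \otimes \cdots \otimes a_q.
\end{equation*}
This operator anticommutes with $b$ and lowers $F$ by one. It therefore induces
an operator on $E^1$, whose transpose $\iota^* : \mcH_n \arr \mcH_{n+1}$
preserves $\mcL$.

\begin{lemma}\label{L:derham}
    The operator $\iota^*$ is an odd derivation of $\mcH$. It kills $H^*(L)$
    and sends $I_i^{(n)}$ to $E_i^{(n+1)}$, up to a common sign.
\end{lemma}
\begin{proof}
    Antisymmetrization identifies the Koszul complex $U(\mfp) \otimes
    \bigwedge^* \mfp$ with a quasi-isomorphic subcomplex of $C_*(U(\mfp))$. On
    this subcomplex $\iota$ induces
    \begin{equation*}
        u \otimes x_1 \wedge \cdots \wedge x_q \mapsto
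            \sum_j (-1)^{j-1} u\,(\partial_z x_j) \otimes
            x_1 \wedge \cdots \widehat{x_j} \cdots \wedge x_q.
    \end{equation*}
    The transpose of right multiplication by $y \in \mfp$ is a derivation of
    $U(\mfp)^*$, namely the left-invariant vector field on the formal group of
    $\mfp$. So $\iota^*$ is an odd derivation, and it kills cochains with
    constant coefficients. In exponential coordinates, the value of this vector
    field at $\phi$ differs from $y$ by a term of the form $[\phi,y_1]$. The
    differential of an invariant function kills such terms. Hence $\iota^*
    I_i^{(n)}$ sends $x$ to the derivative of $I_i^{(n)}$ in the direction
    $\partial_z x$, which is $E_i^{(n+1)}$.
\end{proof}

\subsection{Proof of Theorem \ref{T:homology} and Corollary \ref{C:density}}

By Lemmas \ref{L:traces} and \ref{L:derham}, $\mcL$ contains $R$ and all the
$I_i^{(n)}$ and $E_i^{(n)}$. It also contains $H^*(L)$. Indeed, the spectral
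sequence for $\Tor^Y_*(\C,\C)$ has first term $H_*(\mfp) = H_*(L)$, which lies
in $z$-degree zero. So restriction from $\Ext_Y^*(\C,\C)$ to $H^*(L)$ is an
isomorphism, and we can pull cocycles back along the map $C_*(Y) \arr
C_*(Y,\C)$ given by the counit. By (\ref{E:FGT}), $\mcL = \mcH$.

Thus leading terms of cocycles separate the elements of $E^1$. If a boundary
lies in $F_n$, then its class in $E^1$ is killed by all leading terms in
$\mcH_n$, and so that class is zero. This means that all differentials $d^r$,
$r \geq 1$, of (\ref{E:spectral}) vanish, which proves the first statement of
Theorem \ref{T:homology}.

The differential of $C_*(Y,Y_c)$ differs from $b$ only in the first face, where
$a_0 a_1$ is replaced with $a_0 \tau_c(a_1)$. So it is $b + c\iota$ plus terms
which lower $F$ by at least two. The corresponding spectral sequence has the
same $E^1$-term as (\ref{E:spectral}), and by the previous paragraph its
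differential $d^1$ is induced by $c\iota$. In particular $(\iota^*)^2 = 0$, so
$\iota^*$ kills the $E_i^{(n)}$. By (\ref{E:FGT}) and Lemma \ref{L:derham}, the
restricted dual of $(E^1,\iota)$ is the tensor product of $H^*(L)$ with the
polynomial de Rham complex in the variables $I_i^{(n)}$, $n \geq 0$. For $c
\neq 0$ the Poincar\'e lemma gives $E^2 = H_*(L)$. This lies in $z$-degree
zero, so there are no further differentials, and Theorem \ref{T:homology} is
proved.

Finally, suppose that $a \in Y$ has trace zero on all modules
\begin{equation*}
    \tau_{c_1}^* W_{i_1} \otimes \cdots \otimes \tau_{c_r}^* W_{i_r},
        \qquad r \geq 0.
\end{equation*}
This trace is a polynomial in $c_1,\ldots,c_r$, whose coefficients are the
values at $a$ of the products $\chi_{i_1}^{(n_1)} \cdots \chi_{i_r}^{(n_r)}$.
So all these products vanish at $a$. If $a \in F_n$, then Lemma \ref{L:traces}
shows that the symbol of $a$ is zero in $HH_0(U(\mfp))$. Hence $a \in [Y,Y] +
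F_{n-1}$, and induction on $n$ gives $a \in [Y,Y]$. The converse is clear. \qed

\begin{thebibliography}{KWWY14}

\bibitem[Br88]{Br88} J.-L. Brylinski, \emph{A differential complex for Poisson
manifolds}, J. Differential Geom. 28 (1988), 93--114.

\bibitem[CP94]{CP94} V. Chari and A. Pressley, \emph{A guide to quantum
groups}, Cambridge University Press, 1994.

\bibitem[Co13]{Co13} K. Costello, \emph{Supersymmetric gauge theory and the
Yangian}, arXiv:1303.2632.

\bibitem[De76]{De76} M. Demazure, \emph{A very simple proof of Bott's theorem},
Invent. Math. 33 (1976), 271--272.

\bibitem[Dr87]{Dr87} V. Drinfeld, \emph{Quantum groups}, Proc. ICM (Berkeley,
1986), Amer. Math. Soc., 1987, 798--820.

\bibitem[EM66]{EM66} S. Eilenberg and J. Moore, \emph{Homology and fibrations
I}, Comment. Math. Helv. 40 (1966), 199--236.

\bibitem[Fe91]{Fe91} B. Feigin, \emph{Differential operators on the moduli
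space of $G$-bundles on algebraic curve and Lie algebra cohomologies}, Special
functions (Okayama, 1990), Springer, 1991.

\bibitem[FHT01]{FHT01} Y. F\'elix, S. Halperin, and J.-C. Thomas,
\emph{Rational homotopy theory}, Springer, 2001.

\bibitem[FeT91]{FeT91} P. Feng and B. Tsygan, \emph{Hochschild and cyclic
homology of quantum groups}, Comm. Math. Phys. 140 (1991), 481--521.

\bibitem[FiT19]{FiT19} M. Finkelberg and A. Tsymbaliuk, \emph{Shifted quantum
affine algebras: integral forms in type $A$}, with appendices by A. Tsymbaliuk
and A. Weekes, Arnold Math. J. 5 (2019), 197--283.

\bibitem[FGT08]{FGT08} S. Fishel, I. Grojnowski, and C. Teleman, \emph{The
strong Macdonald conjecture and Hodge theory on the loop Grassmannian}, Ann. of
Math. 168 (2008), 175--220.

\bibitem[FT06]{FT06} E. Frenkel and C. Teleman, \emph{Self-extensions of Verma
modules and differential forms on opers}, Compos. Math. 142 (2006), 477--500.

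\bibitem[GL76]{GL76} H. Garland and J. Lepowsky, \emph{Lie algebra homology and
the Macdonald--Kac formulas}, Invent. Math. 34 (1976), 37--76.

\bibitem[GWX25]{GWX25} S. Gautam, C. Wendlandt, and S. Xu, \emph{On the
uniqueness of Yangians}, arXiv:2506.21904.

\bibitem[Ga02]{Ga02} F. Gavarini, \emph{The quantum duality principle}, Ann.
Inst. Fourier 52 (2002), 809--834.

\bibitem[GK93]{GK93} V. Ginzburg and S. Kumar, \emph{Cohomology of quantum
groups at roots of unity}, Duke Math. J. 69 (1993), 179--198.

\bibitem[Ha86]{Ha86} P. Hanlon, \emph{Cyclic homology and the Macdonald
conjectures}, Invent. Math. 86 (1986), 131--159.

\bibitem[HS53]{HS53} G. Hochschild and J.-P. Serre, \emph{Cohomology of Lie
algebras}, Ann. of Math. 57 (1953), 591--603.

\bibitem[Ka90]{Ka90} V. Kac, \emph{Infinite dimensional Lie algebras}, third
edition, Cambridge University Press, 1990.

\bibitem[KWWY14]{KWWY14} J. Kamnitzer, B. Webster, A. Weekes, and O. Yacobi,
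\emph{Yangians and quantizations of slices in the affine Grassmannian}, Algebra
Number Theory 8 (2014), 857--893.

\bibitem[Ku85]{Ku85} S. Kumar, \emph{Rational homotopy theory of flag varieties
associated to Kac--Moody groups}, Infinite-dimensional groups with
applications, MSRI Publ. 4, Springer, 1985, 233--273.

\bibitem[Le93]{Le93} S. Levendorskii, \emph{On PBW bases for Yangians}, Lett.
Math. Phys. 27 (1993), 37--42.

\bibitem[Lo98]{Lo98} J.-L. Loday, \emph{Cyclic homology}, second edition,
Springer, 1998.

\bibitem[LW90]{LW90} J.-H. Lu and A. Weinstein, \emph{Poisson Lie groups,
dressing transformations, and Bruhat decompositions}, J. Differential Geom. 31
(1990), 501--526.

\bibitem[Ma82]{Ma82} I. G. Macdonald, \emph{Some conjectures for root systems},
SIAM J. Math. Anal. 13 (1982), 988--1007.

\bibitem[MR01]{MR01} J. McConnell and J. Robson, \emph{Noncommutative
Noetherian rings}, revised edition, Amer. Math. Soc., 2001.

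\bibitem[Sl11]{Sl11} W. Slofstra, \emph{Twisted strong Macdonald theorems and
adjoint orbits}, arXiv preprint, 2011.

\bibitem[Te95]{Te95} C. Teleman, \emph{Lie algebra cohomology and the fusion
rules}, Comm. Math. Phys. 173 (1995), 265--311.

\bibitem[Te98]{Te98} C. Teleman, \emph{Borel--Weil--Bott theory on the moduli
stack of $G$-bundles over a curve}, Invent. Math. 134 (1998), 1--57.

\bibitem[We22]{We22} C. Wendlandt, \emph{The restricted quantum double of the
Yangian}, arXiv:2204.00983.

\bibitem[Wi19]{Wi19} S. Witherspoon, \emph{Hochschild cohomology for algebras},
Amer. Math. Soc., 2019.

\end{thebibliography}

\end{document}
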